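\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\mE}{\mathbb E}
\newcommand{\mP}{\mathbb P}
\newcommand{\mQ}{\mathbb Q}
\newcommand{\mL}{\mathbb L}
\newcommand{\mH}{\mathbb H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\pa}{\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

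\title[Decay for the stochastic Manakov equation]
{DESTRUCTION OF SOLITONS IN THE STOCHASTIC MANAKOV EQUATION
WITH NON-COMMUTING NOISE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that polarisation mode dispersion of any positive intensity destroys
the solitons of the focusing cubic Manakov system. For every initial datum of
finite energy, the supremum norm of the solution tends to zero in time average,
almost surely. A Doss--Sussmann transformation with values in $SU(2)$ first
turns the equation into one whose solutions are differentiable in time. We then
show that the expected first absolute moment of the mass is a convex function of
time, up to a sublinear error. It follows that every non-zero solution spreads
ballistically in the mean, and a compactness argument gives the decay.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

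The Manakov system \cite{Man}
\begin{equation}\label{eq:det}
i\pa_tu+\pa_x^2u+|u|^2u=0,\qquad u(t,x)\in\C^2,\quad t>0,\ x\in\R,
\end{equation}
is the standard model of a light pulse in an optical fibre with anomalous
dispersion. The components of $u$ are the two polarisations, $t$ is the distance
along the fibre and $x$ is the retarded time. Equation \eqref{eq:det} has the
soliton solutions
\begin{equation}\label{eq:sol}
u(t,x)=\sqrt2\,b\,e^{ib^2t}\sech(bx)\,z,\qquad b>0,\quad z\in\C^2,\ |z|=1,
\end{equation}
which keep their amplitude for all $t$.

A real fibre is randomly birefringent, so the two polarisations travel at
slightly different, random speeds. This effect is called polarisation mode
dispersion (PMD). Starting from the model of Wai and Menyuk \cite{WM}, de Bouard
and Gazeau \cite{dBG} derived the stochastic Manakov equation
\begin{equation}\label{eq:sm}
\begin{cases}
\displaystyle i\,du+\big(\pa_x^2u+|u|^2u\big)dt
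+i\sqrt\gamma\sum_{k=1}^3\sigma_k\pa_xu\circ dW_k=0,\\
u(0)=u_0.
\end{cases}
\end{equation}
Here $\gamma>0$, $W$ is a Wiener process in $\R^3$, and
\[
\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
\sigma_2=\begin{pmatrix}0&-i\\i&0\end{pmatrix},\qquad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
The basic question about \eqref{eq:sm} is whether the nonlinearity can hold a
pulse together indefinitely. It was observed in \cite{MSGM} that solitons resist
PMD. On the other hand, formal perturbation theory for small $\gamma$ predicts
that a soliton sheds radiation and slowly fades; see \cite{LK,CLV}, and
\cite{Gaz13} for simulations. We know of no proof of this prediction, even for
the data \eqref{eq:sol}. There is no damping to exploit, because the noise
preserves $|\hat u(\xi)|$ for every frequency $\xi$. Small data are no easier,
because a rescaling makes any datum small in $H^1$ without changing $\gamma$.

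In this paper we answer the question for all data and all noise intensities. We
prove that for every $\gamma>0$ and every $u_0\in H^1(\R;\C^2)$,
\begin{equation}\label{eq:intro}
\lim_{T\to\infty}\frac1T\int_0^T\|u(t)\|^2_{L^\infty}\,dt=0
\qquad\text{almost surely.}
\end{equation}
Thus no part of the solution survives as a soliton, a bound state of solitons or
any other localised structure, however it moves. The statement has the form of
the RAGE theorem of linear scattering theory \cite{Rue}. It allows an
exceptional set of times of density zero. We do not remove this set, and we
obtain no rate of decay.

Our starting point is the method of Goldys, Grotowski and Le \cite{GGL}, who
adapted the Doss--Sussmann technique \cite{Doss,Sus} to the
Landau--Lifshitz--Gilbert equation with non-commuting noise. They solve the noise
part separately, obtain a rotation of $\R^3$ at each point of the domain, and use
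it to pass to an unknown that is absolutely continuous in time. We do the same at
each frequency, with $SU(2)$ in place of the rotation group. The resulting
propagator is the one that appears in the mild formulation of \eqref{eq:sm}; see
\cite{dBG,BCD}. The transformed equation obeys bounds that do not depend on the
noise path. This lets us steer the solution by the noise alone, and it gives
compactness path by path. Since the matrices $\sigma_k$ do not commute, the noise
can split any pulse into two distant parts that move away from each other.

The main difficulty is to show that this event has a lasting effect. In one
dimension the attraction is long range, and the usual virial estimate loses a
fixed amount of outgoing momentum on each dyadic time interval. We replace it by
the inequality
\[
\mE\!\int|x|\,|u(t)|^2dx\le\Big(1-\frac tT\Big)\int|x|\,|u_0|^2dx
+\frac tT\,\mE\!\int|x|\,|u(T)|^2dx+cT^{15/16},
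\]
valid for $0\le t\le T$ and $T\ge1$, with $c$ depending only on $\gamma$ and the
mass. The losses are then summable. To prove it we cut the mass at a quantile,
chosen by a maximisation that avoids all places where mass is concentrated.

Earlier rigorous work on \eqref{eq:sm} concerns finite times. Local
well-posedness in $H^1$ and the diffusion approximation are proved in \cite{dBG},
and numerical schemes are analysed in \cite{Gaz14,BCD}. For other stochastic
Schr\"odinger equations, white noise dispersion prevents blow-up at the critical
power \cite{DT} and gives decay of small solutions \cite{DGM}. A large
non-conservative noise gives scattering with high probability \cite{HRZ,SZZ}. In
those models the noise either replaces the dispersion or acts as a strong
damping. Several of our tools come from deterministic theory. The functional in
Lemma~\ref{lem:mor} is the interaction Morawetz functional of \cite{PV,CGT}. The
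maximum in Section~\ref{sec:spread} is modelled on Graf's convex function in
$N$-body scattering \cite{Graf,Der}. The scheme of compactness and rigidity, with
weak continuity of the flow obtained from local smoothing, follows \cite{MM,CK}.
Lemma~\ref{lem:supp} is a simple case of the support theorem \cite{SV}.

Section~\ref{sec:def} fixes the notion of solution and the notation.
Section~\ref{sec:aux} studies the auxiliary equation. In Section~\ref{sec:equ} we
transform \eqref{eq:sm} and derive a priori estimates. Section~\ref{sec:spread}
contains the convexity inequality and the proof of ballistic spreading. The main
theorem is proved in Section~\ref{sec:main}, and some elementary or known facts
are gathered in the Appendix.

The letter $c$ stands for a positive constant that can change from line to line.
Unless we indicate otherwise, it depends only on $\gamma$. Integrals without
limits are taken over $\R$.

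\section{Definition of a solution and the main result}\label{sec:def}

We write $\mL^q$ and $\mH^s$ for the Lebesgue and Sobolev spaces of functions
from $\R$ to $\C^2$. The Fourier transform is unitary, and $P_{\le N}$, $P_{>N}$
are the projections onto the frequencies $|\xi|\le N$, $|\xi|>N$. We put
$F(u)=|u|^2u$. The Wiener process $W$ is given on a filtered probability space
$(\Omega,\cF,(\cF_t),\mP)$ with the usual conditions.

\begin{definition}\label{def:sol}
Let $u_0\in\mH^1$. A solution of \eqref{eq:sm} is an adapted process $u$ with
continuous paths in $\mH^1$ such that, in $\mH^{-1}$,
\begin{equation}\label{eq:ito}
u(t)=u_0+\int_0^t\Big(\big(i+\tfrac{3\gamma}2\big)u_{xx}+iF(u)\Big)ds
-\sqrt\gamma\sum_{k=1}^3\int_0^t\sigma_ku_x\,dW_k,\qquad t\ge0.
\end{equation}
A local solution satisfies these conditions up to a stopping time.
\end{definition}

Our main result says that the solution is global, that it spreads ballistically
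in the mean, and that \eqref{eq:intro} holds. Its full statement is
Theorem~\ref{thm:main}.

If $u$ is a solution and $b>0$, then $bu(b^2t,bx)$ is a solution for the Wiener
process $b^{-1}W(b^2t)$ and the same $\gamma$. This multiplies $\|u\|^2_{\mL^2}$
by $b$. \emph{We therefore assume from now on that all data satisfy
$\|u_0\|_{\mL^2}\le1$.}

With a function $u\in\mH^1$ we associate the densities
\[
\rho=|u|^2,\qquad j=\im(u^*u_x),\qquad S_k=u^*\sigma_ku,\qquad
J_k=\im(u^*\sigma_ku_x),
\]
and the numbers
\[
M=\int\rho,\qquad K=\int|u_x|^2,\qquad A=\int\rho_x^2,\qquad
\mu=\sup_{y\in\R}\int_y^{y+1}\rho.
\]
Let $v=j/\rho$ where $\rho>0$, let $v=0$ elsewhere, and put $w=u_x-ivu$. Then
\begin{equation}\label{eq:alg}
|S|=\rho,\qquad J\cdot S_x=j\rho_x,\qquad |\rho_x|\le2|u||w|.
\end{equation}
The two equalities follow from $\sum_k(u^*\sigma_kz)^2=(u^*z)^2$ with $z=u$ and
$z=u_x$. At every point and for every $V\in\R$ we also have
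\begin{equation}\label{eq:V}
|u_x-iVu|^2=\rho(v-V)^2+|w|^2,\qquad
|j-V\rho|+|J-VS|\le c|u||u_x-iVu|.
\end{equation}

For $\ell>0$ let $\eta_\ell(x)=(2\ell)^{-1}\sech^2(x/\ell)$. A bar always denotes
convolution, $\bar g=\eta_\ell*g$, and for $\ell=0$ we put $\bar g=g$. For
$\ell>0$,
\begin{equation}\label{eq:eta}
\int\eta_\ell=1,\qquad|\eta_\ell'|\le2\ell^{-1}\eta_\ell,\qquad
|\eta_\ell''|\le4\ell^{-2}\eta_\ell,\qquad\bar\rho\le\ell^{-1}.
\end{equation}
The relative kinetic energy of two points is
\begin{equation}\label{eq:e}
\begin{aligned}
e(x,y)&=\tfrac12|u_x(x)|^2\rho(y)+\tfrac12\rho(x)|u_x(y)|^2-j(x)j(y)\\
&=\tfrac12|w(x)|^2\rho(y)+\tfrac12\rho(x)|w(y)|^2
+\tfrac12\rho(x)\rho(y)\big(v(x)-v(y)\big)^2.
\end{aligned}
\end{equation}
We define
\[
\Theta_\ell=\int\big(|u_x|^2\bar\rho-j\bar j\big)\quad(\ell\ge0),\qquad
\cK_\ell=2\ell\,\Theta_\ell=\iint\sech^2\Big(\frac{x-y}\ell\Big)e(x,y)\,dx\,dy
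\quad(\ell>0).
\]
Thus $\Theta_0=\int\rho|w|^2$, and $\cK_\ell$ increases to
$\cK_\infty=MK-(\int j)^2$ as $\ell\to\infty$.

\section{The auxiliary equation for the noise}\label{sec:aux}

In this section we solve the noise part of \eqref{eq:sm} and record the
properties needed later. For $\xi\in\R$ consider the matrix equation
\begin{equation}\label{eq:Z}
dZ_t(\xi)=-i\sqrt\gamma\,\xi\sum_{k=1}^3\sigma_kZ_t(\xi)\circ dW_k,\qquad
Z_0(\xi)=I.
\end{equation}
Its It\^o form has the additional drift $-\frac{3\gamma}2\xi^2Z_t(\xi)$.

\begin{lemma}\label{lem:Z}
Equation \eqref{eq:Z} has a unique strong solution. It takes values in $SU(2)$
and has a version that is continuous in $(t,\xi)$. Moreover:
\begin{enumerate}
\item[(a)] for $s\ge0$, the field $Z_{s+t}(\xi)Z_s(\xi)^*$ is independent of
$\cF_s$ and has the law of $Z$;
\item[(b)] for $\xi_0\in\R$, the field
$\tilde Z_t(\xi)=Z_t(\xi_0)^*Z_t(\xi_0+\xi)$ has the law of $Z$;
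\item[(c)] $\mE\,Z_t(\xi')^*Z_t(\xi)=e^{-3\gamma t(\xi-\xi')^2/2}I$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equation is linear, its coefficients are smooth in $\xi$, and $i\sigma_k$
lies in the Lie algebra of $SU(2)$. The first assertions and (a) are therefore
standard; see \cite{Kun}. For (b), It\^o's formula and $\sigma_k^2=I$ give
\[
d\tilde Z_t=-i\sqrt\gamma\,\xi\sum_kZ_t(\xi_0)^*\sigma_kZ_t(\xi_0)\,
\tilde Z_t\,dW_k-\tfrac{3\gamma}2\xi^2\tilde Z_t\,dt.
\]
We have $Z_t(\xi_0)^*\sigma_kZ_t(\xi_0)=\sum_lR_{kl}(t)\sigma_l$ with an adapted
orthogonal matrix $R(t)$. By L\'evy's theorem
$\tilde W_l=\sum_k\int_0^\cdot R_{kl}\,dW_k$ is a Wiener process, and $\tilde Z$
solves \eqref{eq:Z} for $\tilde W$. Taking expectations in the last display
gives (c).
\end{proof}

Let $U_t$ be the Fourier multiplier with symbol $e^{-it\xi^2}Z_t(\xi)$. It is
unitary on every $\mH^s$ and strongly continuous in $t$.

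\begin{lemma}\label{lem:smooth}
For $s>0$, $N\ge1$ and $f\in\mL^2$,
\[
\mE\int_0^s\big\|e^{-|x|}P_{>N}U_tf\big\|_{\mL^2}^2dt
\le c_sN^{-1}\|f\|^2_{\mL^2}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:Z}(c), for $g\in\mL^2$ we have
$\mE|U_tg|^2=e^{3\gamma t\pa_x^2/2}\big(|e^{it\pa_x^2}g|^2\big)$. For $t\le s$
the heat semigroup maps $e^{-2|x|}$ to a function bounded by $c_se^{-2|x|}$. Take
$g=P_{>N}f$ and apply Lemma~\ref{lem:kpv} to $|\pa_x|^{-1/2}g$.
\end{proof}

For $r\in\R$ put $G_k(r)=e^{-r\sigma_k\pa_x}$. If $f=f_++f_-$ with
$\sigma_kf_\pm=\pm f_\pm$, then
\begin{equation}\label{eq:G}
G_k(r)f=f_+(\cdot-r)+f_-(\cdot+r).
\end{equation}
The next lemma shows that the noise can carry out such shifts in a short time.

\begin{lemma}\label{lem:supp}
Let $G=G_k(r)G_l(r')$, $f\in\mH^1$ and $\varepsilon>0$. Then
$\mP(\|U_\delta f-Gf\|_{\mH^1}<\varepsilon)>0$ for all sufficiently small
$\delta>0$.
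\end{lemma}

\begin{proof}
Let $\beta:[0,\delta]\to\R^3$ be $2r'/(\delta\sqrt\gamma)$ times the $l$-th unit
vector on $[0,\delta/2)$, and $2r/(\delta\sqrt\gamma)$ times the $k$-th unit
vector on $[\delta/2,\delta]$. Let $Z^\beta$ solve \eqref{eq:Z} with $\circ\,dW$
replaced by $\beta\,dt$. Then $Z^\beta_\delta$ is the symbol of $G$. By
Girsanov's theorem, $W-\int_0^\cdot\beta$ is a Wiener process on $[0,\delta]$
under a measure $\mQ$ equivalent to $\mP$. Under $\mQ$ the drift of
$(Z^\beta)^*Z$ is $-\frac{3\gamma}2\xi^2(Z^\beta)^*Z$. Hence
$\mE_\mQ(Z_\delta^\beta)^*Z_\delta=e^{-3\gamma\delta\xi^2/2}I$, and
\[
\mE_\mQ\|U_\delta f-Gf\|_{\mH^1}^2
=2\int(1+\xi^2)\big(1-e^{-3\gamma\delta\xi^2/2}\cos(\delta\xi^2)\big)
|\hat f|^2d\xi.
\]
For small $\delta$ this is less than $\varepsilon^2$. The event in the statement
then has positive probability under $\mQ$, and so under $\mP$.
\end{proof}

\begin{lemma}\label{lem:spin}
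If $f\in\mH^1$ and $f\ne0$, then there are $l$ and $r'$ such that the function
$G_l(r')f$ satisfies $\int J\ne0$.
\end{lemma}

\begin{proof}
Put $s_k=\hat f^*\sigma_k\hat f$, so that $\int J_k=\int\xi s_k\,d\xi$ for the
function $f$. The operator $G_3(r')$ multiplies $s_1+is_2$ by $e^{2ir'\xi}$. If
the assertion fails for $l=3$ and all $r'$, then the integrable function
$\xi(s_1+is_2)$ has zero Fourier transform, so $s_1=s_2=0$. If it also fails for
$l=1$, then in the same way $s_2=s_3=0$. Since $|(s_1,s_2,s_3)|=|\hat f|^2$, this
forces $f=0$.
\end{proof}

\section{Equivalence of solutions and a priori estimates}\label{sec:equ}

We now introduce the new unknown $m(t)=U_t^{-1}u(t)$.

\begin{lemma}\label{lem:equiv}
An adapted process $u$ with continuous paths in $\mH^1$ solves \eqref{eq:sm} up
to a stopping time if and only if, up to that time,
\begin{equation}\label{eq:m}
m(t)=u_0+i\int_0^tU_s^{-1}F\big(U_sm(s)\big)\,ds.
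\end{equation}
\end{lemma}

\begin{proof}
On the range of $P_{\le N}$ the operator $\pa_x$ is bounded, and
\[
dU_t^{-1}=U_t^{-1}\Big(\big(-i+\tfrac{3\gamma}2\big)\pa_x^2\,dt
+\sqrt\gamma\sum_k\sigma_k\pa_x\,dW_k\Big).
\]
Apply the product rule to $U_t^{-1}P_{\le N}u$ and use \eqref{eq:ito}. The
stochastic integrals cancel. The covariation is
$-3\gamma U_t^{-1}P_{\le N}u_{xx}\,dt$, so the second derivatives cancel as well.
Letting $N\to\infty$ gives \eqref{eq:m}. The converse follows from the product
rule for $U_tP_{\le N}m$.
\end{proof}

The integrand in \eqref{eq:m} is Lipschitz on bounded subsets of $\mH^1$, with a
constant independent of the time and of the noise. So there is a unique maximal
solution, and it can cease to exist only if its $\mH^1$ norm becomes unbounded.
This recovers the local theory of \cite[Theorem 1.2]{dBG}. The solution is a
Borel function of $(u_0,Z)$, and by Lemma~\ref{lem:Z}(a) it is a Markov process.
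There are also deterministic constants $\delta_0,C>0$, depending on $u_0$, such
that
\begin{equation}\label{eq:short}
\|u(\delta)-U_\delta u_0\|_{\mH^1}\le C\delta\qquad\text{for }\delta\le\delta_0.
\end{equation}
The numbers $M$, $\int j$ and $K$ are the same for $u$ and $m$. Differentiating
them by means of \eqref{eq:m}, we get
\begin{equation}\label{eq:cons}
\frac{dM}{dt}=0,\qquad\frac d{dt}\int j=0,\qquad\frac{dK}{dt}=2\int j\rho_x.
\end{equation}

\begin{lemma}\label{lem:gal}
The joint law of the processes $\cK_\ell(u(t))$ and
$\iint\chi(x-y)\rho(t,x)\rho(t,y)\,dx\,dy$, for $\ell\in(0,\infty]$ and bounded
continuous $\chi$, does not change if $u_0$ is replaced by
$e^{i\xi_0x}u_0(x+x_0)$.
\end{lemma}

\begin{proof}
This is clear for translations. Put
$(L_tf)(x)=e^{i\xi_0x-i\xi_0^2t}Z_t(\xi_0)f(x-2\xi_0t)$, and define $\tilde U$
from the field $\tilde Z$ of Lemma~\ref{lem:Z}(b). Then $U_tL_0=L_t\tilde U_t$
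and $F(L_tf)=L_tF(f)$. By \eqref{eq:m}, the solution with datum $L_0u_0$ is
$L_t\tilde u(t)$, where $\tilde u$ is the solution determined by
$(u_0,\tilde Z)$. The operator $L_t$ only translates the functions $\rho$
and $e$.
\end{proof}

It\^o's formula gives the following local conservation laws, in the sense of
distributions in $x$:
\begin{equation}\label{eq:local}
\begin{aligned}
d\rho&=\big(-2j_x+\tfrac{3\gamma}2\rho_{xx}\big)dt-\sqrt\gamma\,S_x\cdot dW,\\
dj&=\big(-p_x+\tfrac{3\gamma}2j_{xx}\big)dt-\sqrt\gamma\,J_x\cdot dW,
\qquad p=2|u_x|^2-\tfrac12\rho_{xx}-\tfrac12\rho^2.
\end{aligned}
\end{equation}
Here and in the next lemma the computation is first done for $P_{\le N}u$. After
integration by parts all terms are continuous on $\mH^1$, and
$P_{\le N}F(u)\to F(u)$ in $\mH^1$, so one may let $N\to\infty$. In the same way,
\eqref{eq:local} may be tested against any smooth function that is bounded
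together with its derivatives.

\begin{lemma}\label{lem:mor}
Let $\cM_\ell=\iint\tanh\big(\frac{x-y}\ell\big)j(x)\rho(y)\,dx\,dy$, where the
kernel is $\operatorname{sgn}(x-y)$ if $\ell=0$. Then $|\cM_\ell|\le K^{1/2}$,
and there are continuous local martingales $N^\ell$, starting at zero, such that
\begin{align}
d(\cM_0-2\gamma K)&\ge\big(4\Theta_0+\tfrac12A-c\big)dt+dN^0,\label{eq:M0}\\
d\cM_\ell&\ge\big(2\Theta_\ell-c\ell^{-1}\big)dt+dN^\ell\qquad(\ell\ge1).
\label{eq:Ml}
\end{align}
In both cases the quadratic variation satisfies
$d[N^\ell]\le cK^{1/2}\Theta_\ell\,dt$.
\end{lemma}

\begin{proof}
The bound on $\cM_\ell$ is the Cauchy--Schwarz inequality. The derivative of the
kernel is $2\eta_\ell$, or twice the Dirac mass if $\ell=0$. So \eqref{eq:local}
gives
\begin{equation}\label{eq:Mid}
d\cM_\ell=\Big(4\Theta_\ell+\int\rho_x\bar\rho_x-\int\rho^2\bar\rho
+\gamma\int\big(6j\bar\rho_x-2J\cdot\bar S_x\big)\Big)dt+dN^\ell,
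\end{equation}
where $dN^\ell=2\sqrt\gamma\big(\int(J\bar\rho-S\bar j)\big)\cdot dW$. By
\eqref{eq:V} we have $J=vS+J^0$ with $|J^0|\le c|u||w|$. Hence
\[
|J(x)\rho(y)-S(x)j(y)|
=\big|S(x)\rho(y)\big(v(x)-v(y)\big)+J^0(x)\rho(y)\big|
\le c\big(\rho(x)\rho(y)e(x,y)\big)^{1/2}.
\]
It follows that $d[N^\ell]\le c\,\Theta_\ell(\int\rho\bar\rho)\,dt$, and
$\int\rho\bar\rho\le\|\rho\|_\infty\le K^{1/2}$.

Let $\ell=0$. By \eqref{eq:alg} and \eqref{eq:cons}, the term with $\gamma$ in
\eqref{eq:Mid} equals $4\gamma\int j\rho_x=2\gamma\,dK/dt$. By
Lemma~\ref{lem:gn}(a), $\int\rho^3\le\|\rho\|_\infty^2\le A/2+c$. This proves
\eqref{eq:M0}.

Let $\ell\ge1$. Since $\eta_\ell'$ is odd,
\begin{align*}
\int j\bar\rho_x
&=\frac12\iint\eta_\ell'(x-y)\rho(x)\rho(y)\big(v(x)-v(y)\big),\\
\int J\cdot\bar S_x
&=\iint\eta_\ell'(x-y)
\Big(\tfrac12\big(v(x)-v(y)\big)S(x)+J^0(x)\Big)\cdot S(y).
\end{align*}
By \eqref{eq:eta} and \eqref{eq:e}, the term with $\gamma$ is at most
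$c\ell^{-3/2}\Theta_\ell^{1/2}\le\Theta_\ell+c\ell^{-3}$ in absolute value. Next,
$|\int\rho_x\bar\rho_x|=|\int\rho\bar\rho_{xx}|\le c\ell^{-3}$. Finally,
Lemma~\ref{lem:gn}(b) gives
\[
\int\rho^2\bar\rho=\int\overline{\rho^2}\,\rho
\le\int\overline{|w|^2}\,\rho+c\ell^{-1}\le\Theta_\ell+c\ell^{-1}.
\]
This proves \eqref{eq:Ml}.
\end{proof}

\begin{lemma}\label{lem:apriori}
The solution is global and $\mE K(t)\le c(1+K(0)+t)$. Moreover, there is a
constant $c_0=c_0(\gamma)$ such that, almost surely, for all integers $\ell\ge1$,
\begin{equation}\label{eq:avg}
\limsup_{T\to\infty}\frac1T\int_0^TA\,dt\le c_0,\qquad
\limsup_{T\to\infty}\frac1T\int_0^T\cK_\ell\,dt\le c_0.
\end{equation}
\end{lemma}

\begin{proof}
The process $\cV=2\gamma K-\cM_0+\gamma^{-1}$ satisfies $\cV\ge\gamma K$. By
\eqref{eq:M0}, $\cV(t)\le\cV(0)+ct-N^0_t$. Stopping when $K$ reaches a level
$R>K(0)$, we get
\[
\gamma R\;\mP\big(K\text{ reaches }R\text{ by time }T\big)\le\cV(0)+cT.
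\]
So the solution is global, and Fatou's lemma gives the bound on $\mE K(t)$. With
$T=2^n$ and $R=2^{3n/2}$, the Borel--Cantelli lemma gives $K(t)=O(t^{3/2})$
almost surely. In particular $\cM_\ell(T)=o(T)$.

A continuous local martingale is a time-changed Brownian motion. Hence, for
$T\ge1$ and with finite random constants $C$, $C'$, $C''$,
\[
|N^\ell_T|\le C\big(1+[N^\ell]_T\big)^{5/9}
\le C'\Big(1+T^{3/4}\int_0^T\Theta_\ell\,dt\Big)^{5/9}
\le\int_0^T\Theta_\ell\,dt+C''T^{15/16}.
\]
Insert this into \eqref{eq:M0} and \eqref{eq:Ml} and use $K\ge0$. We obtain
$\int_0^TA\,dt\le cT+o(T)$ and $\int_0^T\Theta_\ell\,dt\le cT/\ell+o(T)$, which
is \eqref{eq:avg}.
\end{proof}

\section{The spreading of mass}\label{sec:spread}

In this section we prove the convexity inequality announced in the introduction
and deduce ballistic spreading. We do not assume that $\int|x|\rho$ is finite, so
we work with increments. Fix $\chi\in C_c^\infty(\R)$ equal to $1$ near $0$. For
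a Lipschitz function $a$ put
\[
h_a(t)=\lim_{R\to\infty}\mE\int a(x)\chi(x/R)\big(\rho(t,x)-\rho(0,x)\big)dx.
\]
If $a$ is smooth and $a''$ is bounded, then \eqref{eq:local},
Lemma~\ref{lem:apriori} and dominated convergence give
\begin{equation}\label{eq:h}
h_a(t)=\int_0^t\mE\int\big(2a'j+\tfrac{3\gamma}2a''\rho\big)dx\,ds.
\end{equation}
A general $a$ differs from $\eta_1*a$ by a bounded function, so the limit always
exists. The map $a\mapsto h_a$ is linear and $|h_a|\le2\sup|a|$. If $a$ is
affine, then $h_a$ is linear in $t$ by \eqref{eq:cons}. We write $h$ for $h_a$
when $a(x)=|x|$.

Let $u_0\ne0$ and $\ell\ge1$. Put $b=\eta_\ell*x_+$, so that $0<b'<1$,
$b''=\eta_\ell$ and $|b-x_+|\le c\ell$. The smoothed mass, momentum and spin to
the right of $x$ are
\[
\Phi(t,x)=\int_x^\infty\bar\rho,\qquad P(t,x)=\int_x^\infty\bar j,\qquad
\Sigma(t,x)=\int_x^\infty\bar S.
\]
We define
\begin{align*}
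\Psi(t,x)&=\int\big(b(y-x)-b(y)\big)\rho(t,y)\,dy\\
&\quad+\int_0^t\big(2P+\tfrac{3\gamma}2\bar\rho\big)(s,0)\,ds
+\sqrt\gamma\int_0^t\Sigma(s,0)\cdot dW.
\end{align*}
If the first moment is finite, this is $\int b(y-x)\rho(t,y)\,dy$ up to a
constant. In all cases $\Psi_x=-\Phi$ and $\mE\Psi(t,0)=h_b(t)$. By
\eqref{eq:local},
\begin{equation}\label{eq:fields}
\begin{aligned}
d\Psi&=\big(2P+\tfrac{3\gamma}2\bar\rho\big)dt+\sqrt\gamma\,\Sigma\cdot dW,\\
d\Phi&=\big(2\bar j-\tfrac{3\gamma}2\bar\rho_x\big)dt
+\sqrt\gamma\,\bar S\cdot dW,\\
dP&=\big(\bar p-\tfrac{3\gamma}2\bar j_x\big)dt+\sqrt\gamma\,\bar J\cdot dW.
\end{aligned}
\end{equation}
Since $\bar\rho>0$, for each $\alpha\in(0,M)$ there is a unique quantile
$X(t,\alpha)$ with $\Phi(t,X)=\alpha$. Put
\[
Y(t,\alpha)=\min_x\big(\Psi(t,x)+\alpha x\big)=\Psi(t,X)+\alpha X,\qquad
\Pi(t,\alpha)=P(t,X).
\]
Then $X$ is decreasing in $\alpha$, $\pa_\alpha Y=X$, and
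\begin{equation}\label{eq:YPsi}
\Psi(t,0)-|X(t,\alpha)|\le Y(t,\alpha)\le\Psi(t,0).
\end{equation}
We call the triple $(X,Y,\Pi)$ a \emph{cut}. We also regard
$(X,Y,\Pi)=(0,\Psi(t,0),P(t,0))$ as a cut, and call it the fixed cut. The
concentration of mass near a point $x$ will be measured by
\begin{equation}\label{eq:B}
B(x)=\sum_{k\in\mathbb Z}e^{-2|k|}
\Big(\int_{x+k\ell}^{x+(k+1)\ell}\rho\Big)^2\le1.
\end{equation}

\begin{lemma}\label{lem:cut}
Every cut satisfies
\[
dY=(2\Pi+r)\,dt+\zeta\cdot dW,\qquad d\Pi=\beta\,dt+\kappa\cdot dW,
\]
where, for some process $\theta$ with $0\le\theta\le K$,
\[
|r|\le c\ell^{-1},\qquad|\zeta|\le c,\qquad|\kappa|^2\le c\ell^{-1}\theta,
\qquad\beta\ge\theta-c\ell^{-1}B(X)-c\ell^{-3}.
\]
\end{lemma}

\begin{proof}
All fields are evaluated at $X$. For a quantile put $V=\bar j/\bar\rho$ and
$n=\bar S/\bar\rho$. For the fixed cut put $V=0$ and $n=0$. In both cases
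$|n|\le1$.

By the implicit function theorem, a quantile is locally a $C^2$ function of the
restriction of $\Phi$ to a bounded interval, regarded as an element of $H^4$. So
it is an It\^o process. We apply the It\^o--Wentzell formula
\cite[Theorem 3.3.1]{Kun} to $\Phi(t,X)=\alpha$. It gives
$dX=g\,dt+\sqrt\gamma\,n\cdot dW$ with
\[
\bar\rho\,g=2\bar j-\tfrac\gamma2(3+|n|^2)\bar\rho_x+\gamma\bar S_x\cdot n.
\]
The same formula, applied to $\Psi(t,X)+\alpha X$ and to $P(t,X)$, gives
\begin{gather*}
r=\tfrac\gamma2(3-|n|^2)\bar\rho,\qquad\zeta=\sqrt\gamma\,\Sigma,\qquad
\kappa=\sqrt\gamma\,(\bar J-V\bar S),\\
\beta=\bar p-2V\bar j-\tfrac\gamma2(3+|n|^2)(\bar j_x-V\bar\rho_x)
+\gamma(\bar J_x-V\bar S_x)\cdot n.
\end{gather*}
By \eqref{eq:fields}, these four identities also hold for the fixed cut. The
bounds on $r$ and $\zeta$ follow.

Regard $V$ as a constant in space and put
\[
\theta=\overline{|u_x-iVu|^2}=\overline{|u_x|^2}-V\bar j.
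\]
By \eqref{eq:V} and \eqref{eq:eta} we have $|\kappa|^2\le c\bar\rho\,\theta$. For
the same reason, the last two terms of $\beta$ are together bounded by
$c\ell^{-1}(\bar\rho\,\theta)^{1/2}\le\theta/2+c\ell^{-3}$. Finally,
\[
\bar p-2V\bar j=2\theta-\tfrac12\bar\rho_{xx}-\tfrac12\overline{\rho^2}
\ge\tfrac32\theta-c\ell^{-3}-c\ell^{-1}B(X).
\]
Here we used Lemma~\ref{lem:gn}(b) and $\overline{|w|^2}\le\theta$.
\end{proof}

Thus the momentum to the right of a cut can decrease appreciably only when mass
is concentrated near the cut. We next select cuts for which this does not happen.
Let $q\ge2$ and
\begin{equation}\label{eq:param}
\ell=q^{13},\qquad L=q^{15},\qquad\lambda=q^8,\qquad\varepsilon=q^{-4}.
\end{equation}
The numbers $\alpha_i=i\varepsilon$ with $i\ge1$ and $\alpha_i<M$ will be called
levels. Let $(X_i,Y_i,\Pi_i)$ be the corresponding cuts, and give the fixed cut
the index $0$. There are at most $q^4+1$ indices. Put
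\[
f_0=Y_0,\qquad f_i=Y_i+L(1+\alpha_i^2)\quad(i\ge1).
\]

\begin{lemma}\label{lem:contact}
If $f_i\ge\max_kf_k-\varepsilon\ell$ at some time, then $B(X_i)\le cq^{-4}$ at
that time.
\end{lemma}

\begin{proof}
From \eqref{eq:B}, $M\le1$ and the form of $\eta_\ell$ we have
$B(x)\le c\ell\bar\rho(x)$. So we may assume that
$\ell\bar\rho(X_i)>8\varepsilon$. By \eqref{eq:eta},
$\bar\rho\ge e^{-2}\bar\rho(X_i)$ within distance $\ell$ of $X_i$. Therefore
\begin{equation}\label{eq:sides}
\int_{X_i-\ell}^{X_i}\bar\rho>\varepsilon,\qquad
\int_{X_i}^{X_i+\ell}\bar\rho>\varepsilon.
\end{equation}
Suppose that $i=0$. By \eqref{eq:sides}, $|X_k|\le\ell$ for some $k\ge1$. Then
\eqref{eq:YPsi} gives $f_k\ge f_0-\ell+L>f_0+\varepsilon\ell$, contrary to the
hypothesis. Hence $i\ge1$.

Write $\alpha=\alpha_i$ and $X=X_i$. Let $\alpha+s$ be any other level, so that
$|s|\ge\varepsilon$. Since $\pa_\alpha Y=X(\alpha)$ is monotone, the hypothesis
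gives
\begin{equation}\label{eq:compare}
s(X+2L\alpha)+Ls^2\le\varepsilon\ell+|s|\,|X(\alpha+s)-X|.
\end{equation}
By \eqref{eq:sides}, both $\alpha+\varepsilon$ and $\alpha-\varepsilon$ are
levels, and their quantiles lie within $\ell$ of $X$. Taking $s=\pm\varepsilon$
in \eqref{eq:compare}, we get $|X+2L\alpha|\le2\ell$.

Now let $k\ge1$ and suppose that $|X(\alpha+s)-X|\le k\ell$. Then
\eqref{eq:compare} gives $Ls^2\le(k+3)\ell|s|$, that is, $|s|\le(k+3)q^{-2}$. The
levels have spacing $\varepsilon$, so
\[
\int_{X-k\ell}^{X+k\ell}\bar\rho\le2(k+3)q^{-2}+2\varepsilon\le ckq^{-2}.
\]
On any interval $I$ of length $\ell$ we have $\int_I\rho\le c\int_I\bar\rho$.
Hence $B(X)\le cq^{-4}\sum_ke^{-2|k|}(1+|k|)^2$.
\end{proof}

\begin{proposition}\label{prop:convex}
Let $a(x)=|x-y|$ with $y\in\R$. For every $u_0\in\mH^1$, $T\ge1$ and
$0\le t\le T$,
\begin{equation}\label{eq:convex}
h_a(t)\le\frac tT\,h_a(T)+cT^{15/16}.
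\end{equation}
\end{proposition}

\begin{proof}
We may assume that $u_0\ne0$ and, by translation, that $y=0$. We show that on
$[0,T]$ the function $h$ is within $cT^{15/16}$ of a convex function. This is
enough, since $h(0)=0$. Enlarging $T$ by a bounded factor if necessary, we may
write $T=q^{16}$ with $q\ge2$. We use the parameters \eqref{eq:param}. Since
$|x|=2x_+-x$ and $|b-x_+|\le c\ell$, we may replace $h$ by $h_b$.

Introduce the smoothed maximum and its weights,
\[
\cY=\lambda\log\sum_ie^{f_i/\lambda},\qquad\pi_i=e^{(f_i-\cY)/\lambda}.
\]
For a family $(g_i)$ write $\av g=\sum_i\pi_ig_i$ and $g_i^\circ=g_i-\av g$. By
\eqref{eq:YPsi},
\begin{equation}\label{eq:close}
0\le\cY-\Psi(t,0)\le2L+\lambda\log(q^4+1)\le cq^{15}.
\end{equation}
With the notation of Lemma~\ref{lem:cut}, It\^o's formula gives
\begin{align}
d\cY&=\Big(2\av\Pi+\av r+\frac1{2\lambda}\av{|\zeta^\circ|^2}\Big)dt
+\av\zeta\cdot dW,\label{eq:dY}\\
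d\pi_i&=\pi_i\Big(\frac2\lambda\Pi_i^\circ+z_i\Big)dt
+\frac{\pi_i}\lambda\,\zeta_i^\circ\cdot dW,\qquad
z_i=\frac{r_i^\circ}\lambda
+\frac{|\zeta_i^\circ|^2-\av{|\zeta^\circ|^2}}{2\lambda^2}.\notag
\end{align}
Note that $\av z=0$ and $|z_i|\le c\lambda^{-2}$. The drift of $\av\Pi$ is
therefore
\[
\av\beta+\frac2\lambda\av{(\Pi^\circ)^2}+\av{z\,\Pi^\circ}
+\frac1\lambda\av{\zeta^\circ\cdot\kappa}.
\]
By Young's inequality, the second and third terms have a sum of at least
$-c\lambda^{-3}$, and the fourth is at least
$-\av\theta-c\lambda^{-2}\ell^{-1}$. By Lemma~\ref{lem:cut}, the drift is at
least $-c\ell^{-1}\av{B(X)}-c\lambda^{-3}$.

An index that does not satisfy the hypothesis of Lemma~\ref{lem:contact} has
weight $\pi_i\le e^{-\varepsilon\ell/\lambda}=e^{-q}$. Hence
\[
\av{B(X)}\le cq^{-4}+(q^4+1)e^{-q}\le cq^{-4},
\]
and the drift of $\av\Pi$ is at least $-cq^{-17}$.

Both $\av\Pi$ and its diffusion coefficient are bounded by $cK^{1/2}$. By
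Lemma~\ref{lem:apriori} we may take expectations, and we find that
$\mE\av\Pi(t)+cq^{-17}t$ is non-decreasing. So on $[0,T]$ the function
$2\int_0^t\mE\av\Pi\,ds$ is within $cq^{-17}T^2=cq^{15}$ of a convex function. By
\eqref{eq:dY} it differs from $\mE\cY(t)-\cY(0)$ by at most $cT/\lambda=cq^8$.
The claim now follows from \eqref{eq:close} and $\mE\Psi(t,0)=h_b(t)$.
\end{proof}

The proposition implies that outgoing momentum at a large distance from the
origin is, in the mean, never lost.

\begin{lemma}\label{lem:out}
For every $u_0\in\mH^1$, $\ell\ge1$ and $t\ge\ell^{1/2}$,
\[
\frac{h(t)}t\ge2\int\tanh(x/\ell)\,j(0,x)\,dx-c\ell^{-1/32}-\frac{c\ell}t.
\]
\end{lemma}

\begin{proof}
Let $a=\eta_\ell*|x|$. Then $a'=\tanh(x/\ell)$, $a''\ge0$ and
$\big|a-|x|\big|\le c\ell$. We have $\int a'j=2P(t,0)-\int j$.
Lemma~\ref{lem:cut} for the fixed cut, with $B\le1$, gives
$\mE\int a'j(t)\ge\int a'j(0)-ct/\ell$. By \eqref{eq:h}, at the time
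$t_0=\ell^{1/2}$,
\[
\frac{h_a(t_0)}{t_0}\ge2\int a'j(0)-c\ell^{-1/2}.
\]
Integrating \eqref{eq:convex} against $\eta_\ell(y)\,dy$ shows that it also holds
for the present function $a$. Thus $h_a(T)/T\ge h_a(s)/s-cT^{-1/16}$ whenever
$T\ge1$ and $T/2\le s\le T$. Apply this to consecutive times in the list
$t_0,2t_0,\dots,2^nt_0,t$, where $2^nt_0\le t<2^{n+1}t_0$. The errors add up to
at most $ct_0^{-1/16}=c\ell^{-1/32}$. Finally, $|h-h_a|\le c\ell$.
\end{proof}

\begin{proposition}\label{prop:ball}
If $u_0\ne0$, then $\liminf_{t\to\infty}h(t)/t>0$.
\end{proposition}

\begin{proof}
For a datum $f$, denote its momentum density by $j_f$ and the corresponding
function $h$ by $h^f$. Put $s(f)=\liminf_{t\to\infty}h^f(t)/t$. By
Lemma~\ref{lem:out} there is $c_1=c_1(\gamma)$ such that
\begin{equation}\label{eq:s}
s(f)\ge2\int\tanh(x/\ell)\,j_f-c_1\ell^{-1/32}\qquad\text{for all }\ell\ge1.
\end{equation}
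Letting $\ell\to\infty$ gives $s(f)\ge0$. The same lemma with $\ell=1$ gives
$h^f(t)/t\ge-c(1+\|f\|_{\mH^1})$ for $t\ge1$. By the Markov property,
$h^{u_0}(\delta+t)=h^{u_0}(\delta)+\mE\,h^{u(\delta)}(t)$. Fatou's lemma now
yields
\begin{equation}\label{eq:super}
s(u_0)\ge\mE\,s\big(u(\delta)\big)\qquad\text{for every }\delta>0.
\end{equation}

By Lemma~\ref{lem:spin} there are $k$, $l$, $r'$ such that $g=G_l(r')u_0$
satisfies $d:=|\int J_k|>0$. Fix $\ell\ge1$ with $c_1\ell^{-1/32}<d/2$. Decompose
$g=g_++g_-$ as in \eqref{eq:G}. The two parts take values in orthogonal complex
lines. So the density $J_k$ of $g$ is $j_{g_+}-j_{g_-}$, and the momentum density
of $\psi=G_k(r)g$ is $j_{g_+}(\cdot-r)+j_{g_-}(\cdot+r)$. Consequently
\[
\int\tanh(x/\ell)\,j_\psi\longrightarrow\pm\int(j_{g_+}-j_{g_-})
\qquad\text{as }r\to\pm\infty.
\]
Choose $r$ so that the left side exceeds $d/2$. This inequality persists in an
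$\mH^1$-neighbourhood of $\psi$, and by \eqref{eq:s} we have $s>d/2$ there. By
Lemma~\ref{lem:supp} and \eqref{eq:short}, for small $\delta$ the state
$u(\delta)$ lies in this neighbourhood with positive probability. Since $s\ge0$,
\eqref{eq:super} gives $s(u_0)>0$.
\end{proof}

\section{The main result}\label{sec:main}

Proposition~\ref{prop:ball} shows that some mass escapes, but it leaves open the
possibility that a localised part remains. We shall see that such a part would
produce, in the limit, a non-zero solution that does not spread ballistically.
The localisation of a function will be measured by
\[
\Xi_\ell=\iint\min\Big(1,\frac{|x-y|^2}{\ell^2}\Big)\rho(x)\rho(y)\,dx\,dy.
\]

\begin{lemma}\label{lem:rigid}
If $u_0\ne0$, then
\[
\liminf_{\ell\to\infty}\Big(\frac1{\ell^2}\int_0^{\ell^2}\mE\,\cK_\infty\,dt\Big)
\Big(\frac1{\ell^2}\int_0^{\ell^2}\mE\,\Xi_\ell\,dt\Big)>0.
\]
\end{lemma}

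\begin{proof}
Multiplication by $e^{i\xi_0x}$ adds $\xi_0\rho$ to $j$. By Lemma~\ref{lem:gal}
we may therefore assume that $\int j=0$, so that $\cK_\infty=MK$. Then
\[
M\Big|\int\tanh(x/\ell)\,j\Big|
=\Big|\iint\big(\tanh(x/\ell)-\tanh(y/\ell)\big)j(x)\rho(y)\,dx\,dy\Big|
\le2\,\Xi_\ell^{1/2}\cK_\infty^{1/2}.
\]
Apply \eqref{eq:h} to $a=\eta_\ell*|x|$. We obtain
\[
\frac{h(\ell^2)}{\ell^2}\le\frac c\ell
+\frac4{M\ell^2}\int_0^{\ell^2}\mE\big(\Xi_\ell^{1/2}\cK_\infty^{1/2}\big)dt.
\]
The lemma follows from the Cauchy--Schwarz inequality and
Proposition~\ref{prop:ball}.
\end{proof}

The next lemma allows us to pass to weak limits. It needs no uniform bound in
$\mH^1$.

\begin{lemma}\label{lem:weak}
Let $f_n,\phi\in\mH^1$, with $f_n\rightharpoonup\phi$ weakly in $\mL^2$. Let
$u_n$ and $\tilde u$ be the solutions with these data and the same noise. Let
$s>0$, and suppose that the random variables
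$\int_0^s\|u_n\|^4_{\mL^\infty}dt$ are tight. Then
\[
D_n:=\big\|e^{-|x|}(u_n-\tilde u)\big\|_{L^2(0,s;\mL^2)}\to0
\quad\text{in probability.}
\]
\end{lemma}

\begin{proof}
Fix $R>0$. Let $\tau_n$ be the smaller of $s$ and the first time at which
$\int_0^t\|u_n\|^4_{\mL^\infty}=R$. By \eqref{eq:m}, for $t\le\tau_n$,
\[
u_n(t)=U_tf_n+i\int_0^t\mathbf 1_{\{r<\tau_n\}}U_tU_r^{-1}F(u_n(r))\,dr,
\qquad\int_0^{\tau_n}\|F(u_n)\|^2_{\mL^2}\,dr\le R.
\]
We use Minkowski's inequality, Lemma~\ref{lem:Z}(a) and Lemma~\ref{lem:smooth}.
They show that
\[
H_n=\sum_{N=1,2,4,\dots}N^{1/4}
\big\|e^{-|x|}P_{>N}u_n\big\|_{L^2(0,\tau_n;\mL^2)}
\]
satisfies $\sup_n\mE H_n<\infty$. So the events
$\Omega_n=\{\tau_n=s,\ H_n\le R'\}$ have probability close to one, uniformly in
$n$, if we take first $R$ and then $R'$ large. It is enough to prove that
$\mathbf 1_{\Omega_n}D_n\to0$ almost surely.

Fix a sample point and any subsequence along which it belongs to $\Omega_n$. The
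functions $m_n=U_t^{-1}u_n$ are bounded in $H^1(0,s;\mL^2)$. Along a further
subsequence they converge weakly in this space to some $m$, and
$m_n(t)\rightharpoonup m(t)$ for each $t$. Put $u=U_tm$. The operator
$e^{-|x|}P_{\le N}$ is compact on $\mL^2$, and the high frequencies are
controlled by $H_n\le R'$. Hence $e^{-|x|}u_n\to e^{-|x|}u$ in $L^2(0,s;\mL^2)$.

We may now assume that $u_n\to u$ almost everywhere. It follows that
$u\in L^4(0,s;\mL^\infty)$ and that $F(u_n)\rightharpoonup F(u)$ in
$L^2(0,s;\mL^2)$. Thus $m$ solves \eqref{eq:m} with datum $\phi$, and
\[
\|u(t)-\tilde u(t)\|_{\mL^2}\le c\int_0^t
\big(\|u\|^2_{\mL^\infty}+\|\tilde u\|^2_{\mL^\infty}\big)
\|u-\tilde u\|_{\mL^2}\,dr.
\]
By Gronwall's lemma $u=\tilde u$. So $D_n\to0$ along the further subsequence,
which proves the claim.
\end{proof}

We can now prove the result described in Section~\ref{sec:def}.

\begin{theorem}\label{thm:main}
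Let $\gamma>0$ and let $u_0\in\mH^1$ be of arbitrary size. Then \eqref{eq:sm} has
a unique global solution $u$, and it has the following properties.
\begin{enumerate}
\item For every exponent $0<q<6$,
\[
\lim_{T\to\infty}\frac1T\int_0^T\|u(t)\|^q_{\mL^\infty}\,dt=0
\qquad\text{almost surely.}
\]
\item If $u_0\ne0$, then
\[
\liminf_{t\to\infty}\frac1t\,\mE\int|x|\,|u(t,x)|^2dx>0.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
By scaling we may assume that $M\le1$. Existence and uniqueness were proved in
Section~\ref{sec:equ}. Part (2) follows from Proposition~\ref{prop:ball}, because
$\mE\int|x|\rho(t)\ge h(t)$.

For part (1), Lemma~\ref{lem:gn}(a) and H\"older's inequality give
\[
\frac1T\int_0^T\|u\|^q_{\mL^\infty}dt
\le c\Big(\frac1T\int_0^T\mu^{q/(6-q)}dt\Big)^{1-q/6}
\Big(\frac1T\int_0^T(1+A)\,dt\Big)^{q/6}.
\]
By \eqref{eq:avg} and $\mu\le1$, it is enough to show that, almost surely, the
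set
\[
\cT=\{t\ge0:\mu(u(t))>\varepsilon\}
\]
has density zero for every $\varepsilon>0$.

\smallskip\noindent\emph{Step 1: a countable family of functionals.}
Define $\Xi_{\ell,N}$ like $\Xi_\ell$, but with the extra factor $(1-|x-y|/N)_+$
in the integrand. It increases to $\Xi_\ell$ as $N\to\infty$. For integers
$\ell,N\ge1$ and a continuous path $z:[0,\ell^2]\to\mH^1$ of mass at most one,
put
\[
\Gamma^1_{\ell,N}(z)=\min\Big(N,\frac1{\ell^2}\int_0^{\ell^2}\cK_N(z(r))\,dr\Big),
\qquad
\Gamma^2_{\ell,N}(z)=\frac1{\ell^2}\int_0^{\ell^2}\Xi_{\ell,N}(z(r))\,dr.
\]
These functionals are bounded, non-negative and non-decreasing in $N$. For such a
functional $\Gamma$, let $\widehat\Gamma(f)$ be its expectation on the solution
with datum $f$.

Fix a sample point at which \eqref{eq:avg} holds and at which the conclusion of
Lemma~\ref{lem:lln} holds for all these functionals. This excludes only a null
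set. Suppose, for a contradiction, that there are $\varepsilon,\delta>0$ and
$T_n\to\infty$ with $|\cT\cap[0,T_n]|\ge\delta T_n$.

\smallskip\noindent\emph{Step 2: choice of times.}
Let $\nu_n$ be the image of the measure
$T_n^{-1}\mathbf 1_{[0,T_n]}(t)\rho(t,x)\rho(t,y)\,dt\,dx\,dy$ under the map
$(t,x,y)\mapsto x-y$. After passing to a subsequence, $\nu_n$ converges vaguely
to a finite measure $\nu$ on $\R$. Choose integers $\ell_i\ge i$, $i\ge1$, with
$\int\min(1,y^2/\ell_i^2)\,d\nu(y)\le8^{-i}$. Put
\[
\Gamma_N=\sum_{i=1}^N\big(2^{-i}\Gamma^1_{\ell_i,N}+4^i\Gamma^2_{\ell_i,N}\big).
\]
The kernel of $\Xi_{\ell_i,N}$ is continuous and has compact support. So the
averages of $\Gamma^2_{\ell_i,N}(u(t+\cdot))$ over $t\in[0,T_n]$ tend to a limit
that is at most $8^{-i}$. By \eqref{eq:avg}, the averages of
$\Gamma^1_{\ell_i,N}(u(t+\cdot))$ have upper limit at most $c_0$. Hence, by
Lemma~\ref{lem:lln}, for every $N$,
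\[
\limsup_{n\to\infty}\frac1{T_n}\int_0^{T_n}
\big(\cK_N+\widehat\Gamma_N\big)(u(t))\,dt\le2c_0+1.
\]
It follows that for every $N$ there is $t_N\in\cT$ such that $f_N=u(t_N)$
satisfies
\begin{equation}\label{eq:select}
\cK_N(f_N)+\widehat\Gamma_N(f_N)\le C:=(2c_0+2)/\delta.
\end{equation}
From now on the $f_N$ are fixed, non-random functions.

\smallskip\noindent\emph{Step 3: the limiting datum.}
By Lemma~\ref{lem:gal}, \eqref{eq:select} is preserved if we translate $f_N$ and
multiply it by $e^{i\xi_Nx}$. We may therefore assume that
\[
\int_0^1|f_N|^2>\varepsilon,\qquad\int_0^1j_{f_N}=0.
\]
Integrate the first line of \eqref{eq:e} over $[-N,N]\times[0,1]$. The term
$j(x)j(y)$ drops out, and $|x-y|\le2N$ on this set. Since $e\ge0$, we get
\[
\frac\varepsilon2\int_{-N}^N|\pa_xf_N|^2\le\cosh^2(2)\,\cK_N(f_N)
\le\cosh^2(2)\,C.
\]
So a subsequence of $(f_N)$ converges locally uniformly, and weakly in $\mL^2$,
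to some $\phi\in\mH^1$. It satisfies $\int_0^1|\phi|^2\ge\varepsilon$, so
$\phi\ne0$.

\smallskip\noindent\emph{Step 4: the limiting solution.}
Let $u_N$ and $\tilde u$ be the solutions with data $f_N$ and $\phi$, driven by a
common noise. Fix $i$ and put $s=\ell_i^2$. By \eqref{eq:select}, for
$N>\max(i,R)$,
\[
\mP\Big(\frac1s\int_0^s\cK_1(u_N)\,dt>R\Big)\le\frac{2^iC}R.
\]
By Lemma~\ref{lem:gn}(a), the hypothesis of Lemma~\ref{lem:weak} is satisfied. So
along a subsequence, almost surely, $u_N(t)\to\tilde u(t)$ in
$\mL^2_{\rm loc}$ for almost every $t\le s$.

For $N\ge N_0\ge i$, monotonicity and \eqref{eq:select} give
$\mE\,\Gamma^1_{\ell_i,N_0}(u_N)\le2^iC$ and
$\mE\,\Gamma^2_{\ell_i,N_0}(u_N)\le4^{-i}C$. The functionals $\cK_{N_0}$ and
$\Xi_{\ell_i,N_0}$ are lower semicontinuous in $\mL^2_{\rm loc}$, by
Lemma~\ref{lem:gn}(c) and by Fatou's lemma respectively. Let $N\to\infty$, using
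Fatou's lemma, and then $N_0\to\infty$, using monotone convergence. We obtain
\[
\frac1{\ell_i^2}\int_0^{\ell_i^2}\mE\,\cK_\infty(\tilde u)\,dt\le2^iC,\qquad
\frac1{\ell_i^2}\int_0^{\ell_i^2}\mE\,\Xi_{\ell_i}(\tilde u)\,dt\le4^{-i}C.
\]
The product of the left sides tends to zero as $i\to\infty$. Since $\phi\ne0$,
this contradicts Lemma~\ref{lem:rigid}.
\end{proof}

\begin{remark}
By part (1), almost surely $\|u(t)\|_{\mL^\infty}\to0$ along a random set of
times of density one. In particular, the Dirac mass at zero is the only invariant
probability measure of \eqref{eq:sm} on $\mH^1$. This remains true if functions
that differ by a translation, a Galilean boost or a constant unitary matrix are
identified, since these operations preserve the supremum norm.
\end{remark}

\begin{remark}
The theorem fails for commuting noise. If only the term $k=3$ is kept in
\eqref{eq:sm}, then $\sqrt2\,e^{it}\sech\big(x-\sqrt\gamma\,W_3(t)\big)\,(1,0)$
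is a solution for every $\gamma$.
\end{remark}

\section{Appendix}

We collect here three auxiliary facts. The first is the local smoothing estimate
of Kenig, Ponce and Vega \cite{KPV}.

\begin{lemma}\label{lem:kpv}
For every $g\in\mL^2$,
\[
\sup_{x\in\R}\int_\R\big||\pa_x|^{1/2}e^{it\pa_x^2}g(x)\big|^2dt
\le c\|g\|_{\mL^2}^2.
\]
\end{lemma}

\begin{lemma}\label{lem:gn}
For functions $u\in\mH^1$ with $M\le1$ and for $\ell\ge1$, the following hold.
\begin{enumerate}
\item[(a)] $\|u\|^6_{\mL^\infty}\le c\mu(1+A)$ and
$\|u\|^4_{\mL^\infty}\le c(1+\cK_1)$.
\item[(b)] $\overline{\rho^2}(x)\le\overline{|w|^2}(x)+c\ell^{-1}B(x)$, with
$B\le1$ as in \eqref{eq:B}.
\item[(c)] $\cK_\ell$ is lower semicontinuous with respect to convergence in
$\mL^2_{\rm loc}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I$ be an interval of length at least one, and put $\mu_I=\int_I\rho$. At
some point of $I$ we have $\rho\le\mu_I$. Integrate $(\rho^{3/2})_x$ and $\rho_x$
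from this point and use \eqref{eq:alg}. This gives
\begin{equation}\label{eq:interval}
\sup_I\rho^{3/2}\le\mu_I^{3/2}+\tfrac32(\mu_IA)^{1/2},\qquad
\sup_I\rho\le\mu_I+2\Big(\mu_I\int_I|w|^2\Big)^{1/2}.
\end{equation}
If $|I|=1$, then $\mu_I\int_I|w|^2\le c\cK_1$ by \eqref{eq:e}. This proves (a).

The second inequality in \eqref{eq:interval} and $\mu_I\le1$ give
$\int_I\rho^2\le e^{-2}\int_I|w|^2+c\mu_I^2$. Take $I=x+[k\ell,(k+1)\ell)$. The
supremum of $\eta_\ell(x-\cdot)$ over $I$ is at most $e^2$ times its infimum, and
at most $c\ell^{-1}e^{-2|k|}$. Multiplying by this supremum and summing over $k$
proves (b).

For (c), let $\chi\in C_c^\infty(\R^2)$ be non-negative. Expanding the square and
integrating by parts, we find
\[
\iint\chi\,e=\frac12\iint\chi\,
\big|(\pa_x-\pa_y)\big(u(x)\otimes u(y)\big)\big|^2
+\frac14\iint\chi_{xy}\,\rho(x)\rho(y).
\]
With respect to convergence in $\mL^2_{\rm loc}$, the first term is lower
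semicontinuous and the second is continuous. Since $e\ge0$, the functional
$\cK_\ell$ is a supremum of such integrals.
\end{proof}

\begin{lemma}\label{lem:lln}
Let $s\ge1$ be an integer, and let $\Gamma$ be a bounded Borel functional of
continuous paths $[0,s]\to\mH^1$ of mass at most one. Let $\widehat\Gamma(f)$ be
its expectation on the solution with datum $f$. Then, almost surely,
\[
\lim_{T\to\infty}\frac1T\int_0^T
\Big(\Gamma\big(u(t+\cdot)\big)-\widehat\Gamma\big(u(t)\big)\Big)dt=0.
\]
\end{lemma}

\begin{proof}
Let $\zeta_k$ be the integral over $[k,k+1]$. These random variables are
uniformly bounded, and $\zeta_k$ is $\cF_{k+s+1}$-measurable. By the Markov
property $\mE(\zeta_k\,|\,\cF_k)=0$. So along each residue class modulo $s+1$
they form a bounded martingale difference sequence, to which the strong law of
large numbers applies.
\end{proof}

\end{document}
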